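\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\T{{\mathbf T}}
\def\E{{\mathbf E}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\done}{\hfill$\square$}

\title{Pairwise independent joinings, Gaussian automorphisms and Poisson suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thouvenot's conjecture is proved: an ergodic Gaussian automorphism of zero entropy has no nontrivial pairwise independent self-joinings. For ergodic Gaussian automorphisms this property (PID) is therefore equivalent to zero entropy. The same property is established for Poisson suspensions over all Sidon constructions with the number of columns tending to infinity, and over all rank-one constructions whose correlations decay at least as a power of the logarithm. In both classes the spectrum may have a Lebesgue component. Thus the question of del Junco and Rudolph is answered for the entire Gaussian class and for a wide class of Poisson suspensions.

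\medskip
MSC: Primary 37A05; Secondary 37A30, 37A35, 37A50.

Keywords: pairwise independent joining, Gaussian automorphism, Poisson suspension, Sidon construction, singular spectrum, mutual information.
\end{abstract}

\section{Introduction}

An orthogonal operator $U$ induces a Gaussian automorphism $G(U)$, and a transformation $T$ preserving an infinite measure induces a Poisson suspension $T_*$. Both act on probability spaces, and we study their joinings. A \emph{joining} of automorphisms $S_1,\dots,S_n$ is an $S_1\times\dots\times S_n$-invariant measure with the given marginals. It is \emph{pairwise independent} if its two-dimensional marginals are product measures, and \emph{trivial} if it is itself the product measure. An automorphism has the property PID if all pairwise independent joinings of $n\ge3$ of its copies are trivial.

For a mixing automorphism $S$, every limit of the expressions
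$$\mu(A\cap S^mB\cap S^{m+n}C),\qquad m,n\to+\infty,$$
is a pairwise independent self-joining. Multiple mixing says that these particular joinings are trivial. It was proved by Leonov \cite{Le} for mixing Gaussian automorphisms and by Roy \cite{Ro} for mixing Poisson suspensions. Ryzhikov \cite{R14} derived it from the ergodicity of Gordin's homoclinic group. A recent preprint \cite{OA} gives it for every mixing automorphism, which solves Rokhlin's problem.

Behind Rokhlin's problem stands the question of del Junco and Rudolph \cite{JR} about \emph{all} joinings: \emph{does every weakly mixing automorphism of zero entropy have the property PID?} Neither multiple mixing nor an ergodic homoclinic group is enough for PID. The shift on $\Z_2^\Z$ has both, and it has the nontrivial joining $(x,y,x+y)$. Positive answers are known for automorphisms with singular spectrum (Host \cite{Ho}), for mixing automorphisms of finite rank (Ryzhikov \cite{R93}), and for flows with Ratner's property (see \cite{Th}). Joinings in which one coordinate is a continuous function of the others were treated in \cite{JdR}. A survey is given in \cite{R24}.

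An ergodic Gaussian automorphism $G(U)$ has zero entropy exactly when the spectral type $\sigma$ of $U$ is singular. But the spectrum of $G(U)$ contains all convolution powers of $\sigma$, and already $\sigma*\sigma$ can be equivalent to Lebesgue measure \cite{NP}. Host's theorem then says nothing about $G(U)$. Joinings are well understood for the Gaussian automorphisms whose ergodic self-joinings are all Gaussian \cite{LPT}, and for their Poisson counterparts \cite{JRR}. Thouvenot conjectured that PID holds in the whole class of zero entropy Gaussian systems (see \cite{KL}). Our main result, Theorem 4.2 with Corollary 4.3, proves this conjecture:

\medskip
\emph{An ergodic Gaussian automorphism has the property PID if and only if its entropy is zero.}

\medskip
What happens for Poisson suspensions? The Sidon constructions of \cite{R14} are a natural test. Their suspensions have zero entropy and can mix fast enough to have a Lebesgue component in the spectrum. In Theorem 6.2 we prove the following:

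\medskip
\emph{Let $T$ be an infinite rank-one construction. If it is a Sidon construction with the number of columns tending to infinity, or if its correlations are $O((\log n)^{-\alpha})$ for some $\alpha>0$, then $T_*$ has the property PID.}

\medskip
The two proofs use one idea. Let $x,y,z$ be pairwise independent. Weaken $x$ by adding Gaussian noise, or by deleting most of its particles. By pairwise independence, this removes almost all the information that $(x,y)$ carries about $z$. However, the part of a triple correlation that is relevant to $z$ can still be computed from the weakened data, because the noise averages out over a long orbit. Hence the correlation is zero. Arguments of this shape come from the Katz--Trevisan bound for locally decodable codes \cite{KT}. In the Gaussian case the averaging of the noise rests on the harmonic analysis theorem from Host's paper \cite{Ho}.

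\section{Noise and information}

We write $I(V;W)$ for mutual information and use the chain rule and the data processing inequality without comment (see \cite{CT}). Logarithms are natural. We also use the entropy inequality
\begin{equation}\label{dv}
\E f(V,W)\le I(V;W)+\E\log\int e^{f(v,W)}\,dP_V(v),
\end{equation}
where $P_V$ is the law of $V$. A \emph{standard Gaussian vector} $\gamma$ has independent, complex, rotation invariant coordinates with $\E|\gamma(a)|^2=1$. Random variables introduced as noise are always independent of everything defined before them.

\head{Thinning.} Let $p$ be the reciprocal of a positive integer. For a standard Gaussian vector $V$ put $V^p=\sqrt p\,V+\sqrt{1-p}\,V^\circ$, where the noise $V^\circ$ is a copy of $V$. For a finite family $V$ of independent Poisson processes, let $V^p$ be obtained by keeping each point independently with probability $p$. The following fact is well known.

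\stat{Lemma 2.1.}{In both cases $I(V^p;W)\le p\,I(V;W)$ for every random element $W$.}

Proof. Let $n=1/p$. Represent $V$ as $(V_1+\dots+V_n)/\sqrt n$ in the first case, and as the superposition of $V_1,\dots,V_n$ in the second. Here the $V_i$ are independent and identically distributed, and given $V$ they are jointly independent of $W$. Each pair $(V_i,W)$ has the law of $(V^p,W)$. By the independence of the $V_i$,
$$\sum_iI(V_i;W)\le I(V_1,\dots,V_n;W)=I(V;W).\eqno\square$$

\head{Random functions on $\Z_N$.} Put $e_a(t)=e^{2\pi i at/N}$. For a random function $f:\Z_N\to\C$ put
$$\la f\ra=\frac1N\sum_tf(t),\qquad \|f\|_q=\bigl(\E\la|f|^q\ra\bigr)^{1/q},\qquad \hat f(a)=\la f\,\bar e_a\ra .$$
For $D\subset\Z_N$ let $P_D$ be the projection onto the span of $\{e_a:a\in D\}$.

\stat{Lemma 2.2.}{Let $\xi=\sum_ac(a)\gamma(a)e_a$, where $\gamma$ is a standard Gaussian vector and $|c(a)|^2\le\rho$. Then $\|\E(\xi|W)\|_2^2\le\rho\,I(\gamma;W)$.}

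Proof. Put $m=\E(\gamma|W)$ and apply (\ref{dv}) to $f=2\,{\rm Re}\sum_a\gamma(a)\overline{m(a)}$. We get $2\E|m|^2\le I(\gamma;W)+\E|m|^2$. \done

\medskip
Let a random function $u$ have its frequencies in a fixed set $D$. Its \emph{blurred copy} is
$$\tilde u=u+|D|^{-1/2}\sum_{a\in D}\gamma^\circ(a)e_a,$$
where the noise $\gamma^\circ$ is a standard Gaussian vector ($\tilde u=0$ if $D$ is empty). If $u$ or $\bar u$ is one of the factors of a product, replacing it by $\tilde u$ or its conjugate does not change the expectation.

\stat{Lemma 2.3.}{For any random elements $V_1,V_2$ defined before the noise,
$$I(V_1;V_2,\tilde u)\le I(V_1;V_2)+|D|\log(1+\|u\|_2^2).$$}

Proof. We have $I(V_1;\tilde u\,|V_2)\le I(V_1,V_2,u;\tilde u)=I(u;\tilde u)$. By the capacity formula for the Gaussian channel, this is at most $\sum_{a\in D}\log(1+|D|\,\E|\hat u(a)|^2)$. It remains to use the concavity of the logarithm. \done

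\section{Products of Gaussian trigonometric polynomials}

This section contains the finite form of the main theorem. We consider sequences of finite systems. The index of the sequence is not written, and limits and the symbols $o,O$ refer to it. The numbers $k,l$ of factors stay fixed.

\head{Frequencies of comparable weight.} For $K\subset\Z_N$ let
$${\cal E}(K)=\#\{(a,b,a',b')\in K^4:\ a+b=a'+b'\}$$
be the additive energy.

\stat{Proposition 3.1.}{Let $k,l\ge0$ and $k+l\ge1$. Suppose that $K\subset\Z_N$ and $d>0$ satisfy $|K|\le d$ and ${\cal E}(K)=o(d^3)$. Let $\gamma_1,\dots,\gamma_k,\beta_1,\dots,\beta_l$ be independent standard Gaussian vectors in $\C^K$, and let
$$\xi_i=\sum_{a\in K}c_i(a)\gamma_i(a)e_a,\qquad \eta_j=\sum_{a\in K}c'_j(a)\beta_j(a)e_a,\qquad |c_i(a)|^2,\ |c_j'(a)|^2\le C/d,$$
with a constant $C$. Put $\gamma=(\gamma_i)$, $\beta=(\beta_j)$. If a random function $g$ satisfies
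$$\|g\|_2=O(1),\qquad I(\gamma;g)=o(d),\qquad I(\beta;g)=o(d),$$
then $S=\E\la g\,\xi_1\cdots\xi_k\,\eta_1\cdots\eta_l\ra\to0$.}

Proof. The values of $\xi_i$ and $\eta_j$ are Gaussian with variance at most $C$. So every $L^q$ norm of any product of them is bounded. By H\"older's inequality with exponents $4$ and $4/3$, replacing $g$ by $g\mathbf 1_{|g|\le M}$ changes $S$ by $O(M^{-1/2})$. It does not increase the information. Hence we may assume that $g$ is bounded by a constant.

If $l=0$, put $W=(g,\gamma_2,\dots,\gamma_k)$. Then $I(\gamma_1;W)\le I(\gamma;g)=o(d)$, and Lemma 2.2 gives
$$|S|\le\|\E(\xi_1|W)\|_2\,\|g\xi_2\cdots\xi_k\|_2\to0.$$
The case $k=0$ is the same. Now let $k,l\ge1$. We use induction on $k+l$.

\smallskip
\emph{Step 1. A bound for the total information.} Replace $\beta$ by $(\beta+\beta^\circ)/\sqrt2$, where the noise $\beta^\circ$ is a copy of $\beta$. This multiplies $S$ by $2^{-l/2}$ and preserves the hypotheses. The new vector satisfies $I(\beta;\gamma,g)\le l\,d\log2$. Therefore, from some index on,
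\begin{equation}\label{total}
I(\gamma;\beta,g)\le I(\gamma;g)+I(\beta;\gamma,g)\le l\,d .
\end{equation}

\emph{Step 2. Noise is almost invisible on $-K$.} Let $n(\theta)$ be the number of pairs $(a,b)\in K^2$ with $a+b+\theta=0$. Then $n(\theta)\le d$ and $\sum n(\theta)^2={\cal E}(K)$. Choose $\eps\to0$ so slowly that the set
$$D=\{\theta:\ n(\theta)>\eps d\}$$
satisfies $|D|\le{\cal E}(K)/(\eps d)^2=o(d)$.

Let the noise $\gamma^\circ$ be a copy of $\gamma$, and put $\zeta_i=\sum_{a\in K}c_i(a)\gamma_i^\circ(a)e_a$. If $w$ is independent of $\gamma_i^\circ$, then
\begin{equation}\label{noise}
\|P_{-K}(\zeta_iw)\|_2^2=\sum_{a,b\in K}|c_i(a)|^2\,\E|\hat w(-a-b)|^2\le C\eps\|w\|_2^2+C\|P_Dw\|_2^2 .
\end{equation}
We shall apply this to the products
$$w=g\prod_{i'\ne i}\xi'_{i'}\prod_{j\ge2}\eta_j,\qquad \xi'_{i'}\in\{\xi_{i'},\zeta_{i'}\}.$$
We claim that one may assume $\|w\|_2=O(1)$ and $\|P_Dw\|_2\to0$ for all of them.

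Let $k+l>2$. The first bound holds because $g$ is bounded. Put $u=P_Dw$. Then
$$\|u\|_2^2=\E\la w\,\overline{\tilde u}\ra .$$
The right side has the form of $S$, with $(k-1,l-1)$ in place of $(k,l)$ and $g\,\overline{\tilde u}$ in place of $g$. The new function is bounded in $L^2$. It satisfies both information conditions by Lemma 2.3, since $|D|=o(d)$. So $\|u\|_2\to0$ by induction.

Let $k=l=1$, so that $w=g$. Put $u=P_Dg$. By Lemma 2.3, $I(\gamma,\beta;\tilde u)=o(d)$. The case $(2,0)$, already proved, gives $\E\la u\,\xi_1\eta_1\ra=\E\la\tilde u\,\xi_1\eta_1\ra\to0$. So we may replace $g$ by $g-u$. This is a function of $g$, hence the hypotheses and (\ref{total}) remain valid, and now $P_Dw=0$. The claim is proved. From here on we use only the $L^2$ bound for $g$.

\smallskip
\emph{Step 3. Thinning.} Fix $p$ as in Lemma 2.1. Put $\gamma^p=\sqrt p\,\gamma+\sqrt{1-p}\,\gamma^\circ$, $\kappa=\sqrt{(1-p)/p}$, and
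$$v=g\prod_i\xi_i\prod_{j\ge2}\eta_j,\qquad v_p=g\prod_i(\xi_i+\kappa\zeta_i)\prod_{j\ge2}\eta_j .$$
The function $v_p$ is determined by $W=(\gamma^p,g,\beta_2,\dots,\beta_l)$. The difference $v_p-v$ is a fixed linear combination of products $\zeta_iw$ from Step 2. By (\ref{noise}),
\begin{equation}\label{decode}
\|P_{-K}(v_p-v)\|_2\to0 .
\end{equation}
On the other hand, the chain rule, Lemma 2.1 and (\ref{total}) give
$$I(\beta_1;W)\le I(\beta;g)+I(\gamma^p;\beta,g)\le o(d)+p\,l\,d .$$
Put $\varphi=\E(\eta_1|W)$. By Lemma 2.2, $\|\varphi\|_2^2\le Clp+o(1)$. Also $\|\varphi\|_8\le\|\eta_1\|_8=O(1)$. So
$$\|\varphi\|_4\le\|\varphi\|_2^{1/3}\|\varphi\|_8^{2/3}\le C'p^{1/6}+o(1),$$
with $C'$ independent of $p$. The noise is centered, and the frequencies of $\varphi$ lie in $K$. Hence
$$S=\E\la\eta_1v_p\ra=\E\la\varphi v_p\ra=\E\la\varphi v\ra+\E\la\varphi\,P_{-K}(v_p-v)\ra .$$
The last term tends to zero by (\ref{decode}). The term before it is at most $\|\varphi\|_4\|v\|_{4/3}$ in modulus, and $\|v\|_{4/3}=O(1)$ does not depend on $p$. Thus $\limsup|S|\le C''p^{1/6}$. Letting $p\to0$ finishes the proof. \done

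\head{Arbitrary weights.} For a probability vector $s=(s_a)$ on $\Z_N$ put
$$\Delta(s)=\max_{b'\in\Z_N}\ \sum_{a,b\in\Z_N}(s_a\,s_b\,s_{a+b+b'})^{2/3}.$$
Suppose that $s_a\ge1/d$ for all $a\in K$. Then $|K|\le d$, and for each $b'$ there are at most $d^2\Delta(s)$ pairs $(a,b)\in K^2$ with $a+b-b'\in K$. Consequently
\begin{equation}\label{energy}
{\cal E}(K)\le d^3\Delta(s).
\end{equation}

\stat{Theorem 3.2.}{Let $k,l\ge1$ and $\Delta(s)\to0$. Let $\gamma_1,\dots,\gamma_k,\beta_1,\dots,\beta_l$ be independent standard Gaussian vectors indexed by $\Z_N$, and let
$$\xi_i=\sum_ac_i(a)\gamma_i(a)e_a,\qquad \eta_j=\sum_ac'_j(a)\beta_j(a)e_a,\qquad |c_i(a)|^2,\ |c'_j(a)|^2\le s_a .$$
Suppose that a random function $g$ is bounded by a constant $M$, is independent of $\gamma=(\gamma_i)$, and is independent of $\beta=(\beta_j)$. Then $S=\E\la g\,\xi_1\cdots\xi_k\,\eta_1\cdots\eta_l\ra\to0$.}

Proof. We may pass to subsequences freely. Discard the frequencies with $s_a=0$, and call $\log(1/s_a)$ the \emph{depth} of $a$. At most $e^x$ frequencies have depth $\le x$. For an interval $J\subset\R$, let $s(J)$ be the total weight of the frequencies with depth in $J$. Let $\xi_i^J$ be the part of $\xi_i$ carried by them.

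Expand $\xi_1\cdots\xi_k$ into monomials. Let $\Xi(J)$ be the sum of the monomials in which the greatest of the $k$ depths lies in $J$. If $J^-$ is the half-line to the left of $J$, then
\begin{equation}\label{tele}
\Xi(J)=\sum_{i=1}^k\ \Bigl(\prod_{i'<i}\xi_{i'}^{J^-}\Bigr)\ \xi_i^J\ \Bigl(\prod_{i'>i}\xi_{i'}^{J^-\cup J}\Bigr).
\end{equation}
Define $\Upsilon(J)$ in the same way from $\eta_1\cdots\eta_l$. Put
$$B(J,J')=\E\la g\,\Xi(J)\Upsilon(J')\ra .$$
This expression is additive in each argument, and $S=B(\R,\R)$.

\smallskip
(i) \emph{If the distance between $J$ and $J'$ is at least $R$, then $|B(J,J')|\le Ce^{-R/2}$, where $C$ depends only on $k,l,M$.}

By symmetry we may assume that $J$ lies to the right of $J'$. Put $x=\inf J$. Expand both $\Xi(J)$ and $\Upsilon(J')$ as in (\ref{tele}). In each term, every $\eta$-factor involves at most $e^{x-R}$ frequencies. Replace these factors by their blurred copies. Let $\xi_i^J$ be the distinguished factor of the term. Let $W$ consist of $g$, the blurred copies, and the vectors $\gamma_{i'}$, $i'\ne i$. Since $g$ is independent of $\gamma$, Lemma 2.3 gives $I(\gamma_i;W)\le le^{x-R}$. The squared coefficients of $\xi_i^J$ do not exceed $e^{-x}$. So $\|\E(\xi_i^J|W)\|_2^2\le le^{-R}$ by Lemma 2.2. The product of the other factors is a function of $W$ with bounded $L^2$ norm, and (i) follows.

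\smallskip
(ii) \emph{If $R$ is fixed and $J,J'\subset[x-R,x+R]$, where $x,J,J'$ may vary along the sequence, then $B(J,J')\to0$.}

Fix $\delta>0$. Pass to a subsequence along which $s([x-r,x])$ converges for every integer $r\ge0$. The limits increase with $r$ and are at most $1$. So there are a constant $r>R$ and a slowly growing sequence $r'\to\infty$ such that eventually $s([x-r',x-r))<\delta$.

Expand $B(J,J')$ using (\ref{tele}). In each term all factors have depths at most $x+R$, and some factor has depths at least $x-R$. Split every factor into three parts: \emph{low} (depth less than $x-r'$), \emph{middle}, and \emph{high} (depth at least $x-r$). The terms containing a middle part contribute $O(\sqrt\delta)$ by H\"older's inequality. Every other nonzero term contains at least one high part.

Put $d=e^{x+R}$, and let $K$ be the set of frequencies with depth in $[x-r,x+R]$. Then $|K|\le d$, and ${\cal E}(K)=o(d^3)$ by (\ref{energy}). The squared coefficients of the high parts are at most $e^{r+R}/d$. Each low part involves at most $e^{x-r'}=o(d)$ frequencies. Replace the low parts by blurred copies and include them as factors in $g$. By Lemma 2.3 the new $g$ satisfies the conditions of Proposition 3.1. So each of these terms tends to zero. As $\delta$ is arbitrary, (ii) follows.

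\smallskip
Now fix $\delta\in(0,1)$ again. Using the quantiles of the depth, divide $\R$ into at most $3/\delta$ intervals $J_\alpha$, each of which is a single point or has $s(J_\alpha)\le\delta$. The diagonal terms $B(J_\alpha,J_\alpha)$ for single points tend to zero by (ii). For the other diagonal terms we use the independence of $\gamma$ and $\beta$ and the orthogonality of distinct monomials:
$$\Bigl\|\sum_\alpha\Xi(J_\alpha)\Upsilon(J_\alpha)\Bigr\|_2^2=\sum_\alpha\|\Xi(J_\alpha)\|_2^2\,\|\Upsilon(J_\alpha)\|_2^2\le k\delta .$$
Their total contribution is therefore at most $M\sqrt{k\delta}$.

For $\alpha\ne\alpha'$ choose a point $x$ separating $J_\alpha$ from $J_{\alpha'}$. Cut each of the two intervals into its parts inside and outside $[x-R,x+R]$. The pair of inner parts is covered by (ii), and the other three pairs by (i). Altogether
$$\limsup|S|\le M\sqrt{k\delta}+27\,\delta^{-2}Ce^{-R/2}.$$
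Let first $R\to\infty$ and then $\delta\to0$. \done

\section{Gaussian automorphisms of zero entropy}

\head{Singular measures.} Let $\T=\R/\Z$ and $\Gamma=\{(t_1,t_2,t_3)\in\T^3:\ t_1+t_2+t_3=0\}$. We use the following result of Host \cite{Ho} (see also \cite[\S4]{R24}).

\medskip
\emph{Let $\rho$ be a finite measure on $\T$. Let $\tau$ be a finite measure on $\Gamma$ whose projections onto the three two-dimensional faces of $\T^3$ are absolutely continuous with respect to $\rho\times\rho$. Then the projection of $\tau$ onto the first circle is the sum of a discrete and an absolutely continuous measure.}

\stat{Lemma 4.1.}{Let $\sigma$ be a continuous singular probability measure on $\T$, and let $s^N_a=\sigma\bigl([\frac aN,\frac{a+1}N)\bigr)$. Then $\Delta(s^N)\to0$ as $N\to\infty$.}

Proof. Let $b'=b'(N)$ give the maximum in the definition of $\Delta(s^N)$. It suffices to consider subsequences along which $b'/N$ tends to some $\theta\in\T$. Define probability measures $\nu_1^N,\nu_2^N,\nu_3^N$ on $\Gamma$ by giving the point $(\frac aN,\frac bN,-\frac{a+b}N)$ the weights
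$$s^N_b\,s^N_{a+b+b'},\qquad s^N_a\,s^N_{a+b+b'},\qquad s^N_a\,s^N_b$$
respectively. Then $\Delta(s^N)$ is the sum, over these points, of the geometric mean of the three weights.

Put $\sigma_1=\sigma_2=\sigma$, and let $\sigma_3$ be the image of $\sigma$ under $t\mapsto\theta-t$. The measures $\nu_i^N$ converge weakly to a measure $\nu_i$ under which the two coordinates $t_j$, $j\ne i$, are independent with laws $\sigma_j$. Suppose that $\tau$ is absolutely continuous with respect to each of $\nu_1,\nu_2,\nu_3$. Host's result applies with $\rho=\sigma+\sigma_3$. But the projection of $\tau$ onto the first circle is continuous and singular. Hence $\tau=0$.

Thus the minimum of the densities of the $\nu_i$ with respect to $\nu_1+\nu_2+\nu_3$ vanishes almost everywhere. So $\Gamma$ is the union of three Borel sets, the $i$-th of which is $\nu_i$-null. Enlarge them to open sets of small measure, and shrink this open cover to a closed one. For any $\eps>0$ we get closed sets $F_1,F_2,F_3$ covering $\Gamma$ with $\nu_i(F_i)<\eps$. By H\"older's inequality,
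$$\limsup\Delta(s^N)\le\limsup\sum_i\nu_i^N(F_i)^{1/3}\le3\eps^{1/3}.\eqno\square$$

\head{Gaussian automorphisms.} Let $U$ be an orthogonal operator on a separable real Hilbert space $\cal H$. Let $X(h)$, $h\in\cal H$, be the centered Gaussian process with covariance $(h,h')$. The automorphism $G(U)$ is defined by $X(h)\circ G(U)=X(Uh)$. It is ergodic exactly when $U$ has continuous spectrum \cite{KSF}. In that case it has zero entropy exactly when $U$ has singular spectrum \cite{dR}. The constants and the Wick products ${:}X(h_1)\cdots X(h_k){:}$, $k\ge1$, span a dense subspace of $L^2$. The Wick products have zero mean \cite{Ja}.

\stat{Theorem 4.2.}{Let $G(U)$ and $G(U')$ be ergodic Gaussian automorphisms of zero entropy, and let $Q$ be any automorphism of a standard probability space. Then every pairwise independent joining $\nu$ of $G(U)$, $Q$, $G(U')$ is trivial.}

Proof. Let $X,X'$ be the two Gaussian processes, and let $y$ be the point of the phase space of $Q$. It suffices to show that
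\begin{equation}\label{goal}
\int {:}X(h_1)\cdots X(h_k){:}\ \,f(y)\ {:}X'(h'_1)\cdots X'(h'_l){:}\ d\nu=0
\end{equation}
for $k,l\ge1$, bounded $f$, and nonzero vectors $h_i,h'_j$. Indeed, if a Wick product is replaced by a constant, the integral factorizes by pairwise independence. Rescale the vectors so that the sum $\sigma$ of their $k+l$ spectral measures is a probability measure. It is continuous and singular.

We first make the factors independent. Enlarge the probability space so that $X=(X_1+\dots+X_k)/\sqrt k$. Here the $X_i$ are independent copies of $X$, and given $X$ they are jointly independent of $(y,X')$. Let the noise $X_1^\circ,\dots,X_k^\circ$ consist of $k$ further independent copies. Put
$$\xi_i(t)=\frac{X_i(U^th_i)+\sqrt{-1}\,X_i^\circ(U^th_i)}{\sqrt2},\qquad t\in\Z .$$
These are independent, rotation invariant, stationary complex Gaussian processes. The spectral measure of $\xi_i$ is that of $h_i$. A product of independent Gaussian variables is their Wick product, and conditional expectation acts on a Wick product factor by factor. Hence
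$$\E\bigl(\xi_1(t)\cdots\xi_k(t)\,\big|\,X,y,X'\bigr)=(2k)^{-k/2}\ {:}X(U^th_1)\cdots X(U^th_k){:}\,.$$
Construct $\eta_1,\dots,\eta_l$ from $X'$ in the same way, using independent auxiliary randomness. The three objects $(\xi_i)$, $y$, $(\eta_j)$ are pairwise independent. Since $\nu$ is invariant, the number
$$S_0=\E\ f(Q^ty)\prod_i\xi_i(t)\prod_j\eta_j(t)$$
does not depend on $t$. It equals the integral in (\ref{goal}) multiplied by a positive constant.

Write the spectral representation $\xi_i(t)=\int_\T e^{2\pi\sqrt{-1}\,t\theta}\,Z_i(d\theta)$, and put
$$\xi_i^N=\sum_{a\in\Z_N}Z_i\bigl([\tfrac aN,\tfrac{a+1}N)\bigr)\,e_a .$$
Define $\eta_j^N$ likewise. The coefficients are independent, rotation invariant Gaussian variables, with variances at most $s^N_a$. Fix $M>1$ and put $L=\lfloor N/M\rfloor$. For $0\le t<L$, the Gaussian variable $\xi_i(t)-\xi_i^N(t)$ has standard deviation at most $2\pi/M$, and the same holds for $\eta_j$. Let
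$$g(t)=\frac NL\,f(Q^ty)\quad(0\le t<L),\qquad g(t)=0\quad(L\le t<N).$$
By H\"older's inequality,
$$\Bigl|S_0-\E\Bigl\la g\prod_i\xi_i^N\prod_j\eta_j^N\Bigr\ra\Bigr|\le\frac CM,$$
where $C$ does not depend on $M$ or $N$. For fixed $M$ the function $g$ is bounded uniformly in large $N$. By Lemma 4.1 and Theorem 3.2, the expectation tends to zero as $N\to\infty$. So $|S_0|\le C/M$ for every $M$, and $S_0=0$. \done

\stat{Corollary 4.3.}{An ergodic Gaussian automorphism has the property PID if and only if its entropy is zero.}

Proof. Let the entropy be zero, and consider a pairwise independent self-joining of order $n\ge3$. By induction, any $n-1$ coordinates are independent. Regard the $n-2$ middle coordinates as a single automorphism $Q$ and apply Theorem 4.2.

If the entropy is positive, then by Sinai's theorem there is a Bernoulli factor on two symbols. Add $\eps(-1)^{a+b+c}$, with $\eps>0$ small, to the product law of three symbols $a,b,c\in\{0,1\}$. This does not change the two-dimensional marginals. The $\Z$-th power of the resulting law is a nontrivial pairwise independent self-joining of the factor. Its relatively independent extension is such a joining of the whole automorphism. \done

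\medskip
Ryzhikov proved that a pairwise independent joining of three automorphisms is trivial as soon as one of them has the property PID (\cite{R94}, see \cite[\S4]{R24}). So in Theorem 4.2 one Gaussian coordinate is enough. The property PID also passes to factors, by the lifting just used. In particular, it holds for the Newton--Parry automorphism \cite{NP}, which has zero entropy and countable Lebesgue spectrum.

\section{Sidon constructions and the overlap of orbits}

A rank-one construction $T$ is built from an increasing sequence of towers
$$X_j=E_j\sqcup TE_j\sqcup\dots\sqcup T^{h_j-1}E_j .$$
To obtain $X_{j+1}$, one cuts $X_j$ into $r_j\ge2$ columns of equal width, puts spacers on top of the columns, and stacks them. We assume that $X=\bigcup X_j$ has infinite measure $\mu$. Put
$$w_j=\mu(E_j)=\frac{w_1}{r_1\cdots r_{j-1}},\qquad \Lambda_j=\log\frac1{w_j}.$$
During $h_j$ consecutive steps, an orbit visits each level of $X_j$ at most once. Following \cite{R14}, we call $T$ a \emph{Sidon construction} if, for all $j$ and $h_j<n\le h_{j+1}$, the set $X_j\cap T^nX_j$ lies in a single column of $X_j$.

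Fix a tower $A=X_{j_0}$ and put $u_n=\mu(A\cap T^nA)$. We say that $T$ has \emph{small overlaps} if there is $\delta>0$ such that, for all $j_0$ and all integers $q\ge1$,
\begin{equation}\label{overlap}
\eps_j:=w_j\sum_{|n|<h_j}u_n\Bigl((1+\Lambda_j^\delta u_n)^q-1\Bigr)\to0,\qquad j\to\infty .
\end{equation}
Informally, two independent particles meet in $A$ much less often than one particle returns to $A$.

\stat{Lemma 5.1.}{If $\mu(E_1\cap T^nE_1)=O((\log n)^{-\alpha})$ for some $\alpha>0$, then $T$ has small overlaps.}

Proof. The set $A$ is covered by finitely many shifts of $E_1$, so $u_n=O((\log|n|)^{-\alpha})$. Take $\delta=\alpha/2$. The terms with $|n|\le w_j^{-1/2}$ contribute $O(w_j^{1/2}\Lambda_j^{\delta q})=o(1)$ to $\eps_j$. For the other $n$ we have $\Lambda_j^\delta u_n\to0$ uniformly. Finally, $A$ consists of $\mu(A)/w_j$ levels of $X_j$, so $w_j\sum_{|n|<h_j}u_n\le2\mu(A)^2$. \done

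\stat{Lemma 5.2.}{For a Sidon construction, $\sum_{|n|\le h_j}u_n^2=O(5^j)$. If in addition $r_j\to\infty$, then $T$ has small overlaps.}

Proof. Let $j\ge j_0$ and $\Sigma_j=\sum_{|n|\le h_j}u_n^2$. Let $b(k)$ be $w_j$ times the number of $\ell$ such that the levels of $X_j$ with numbers $\ell$ and $\ell+k$ both lie in $A$. Then $b(k)\le u_k$, and $b(k)=0$ for $|k|\ge h_j$. With $\pi(n)=\mu(E_j\cap T^nE_j)/w_j$ we have
$$u_n=\sum_{|k|<h_j}b(k)\,\pi(n+k).$$
Let $h_j<n\le h_{j+1}$. Let $E'\subset E_j$ be the base of a column containing $X_j\cap T^nX_j$. Then
$$w_j\sum_{0\le k<h_j}\pi(n+k)=\mu(E_j\cap T^nX_j)\le\mu(E'),$$
$$w_j\sum_{0\le k<h_j}\pi(n-k)=\mu(X_j\cap T^nE_j)=\sum_{0\le k<h_j}\mu(E'\cap T^{n-k}E_j)\le\mu(E').$$
Since $\mu(E')=w_j/r_j$, the Cauchy--Schwarz inequality gives
$$u_n^2\le\frac2{r_j}\sum_kb(k)^2\,\pi(n+k).$$
The set $E_j$ consists of $r_j$ levels of $X_{j+1}$. So the sum of $\pi$ over any $h_{j+1}$ consecutive integers is at most $r_j$. Therefore $\sum_{h_j<n\le h_{j+1}}u_n^2\le2\Sigma_j$, and $\Sigma_{j+1}\le5\Sigma_j$.

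For $\delta=1$ we obtain $\eps_j=O(w_j\Lambda_j^q\,5^j)$. If $r_j\to\infty$, then $5^j=w_j^{-o(1)}$, and $\eps_j\to0$. \done

\medskip
For a Sidon construction we also have $u_n\le\mu(A)/r_j$ when $h_j<n\le h_{j+1}$ and $j\ge j_0$. If $r_j\ge3^j$, then Lemma 5.2 gives $\sum u_n^4<\infty$. The convolution square of the spectral measure of $\mathbf 1_A$ is then absolutely continuous. So the suspensions over such constructions lie outside the scope of Host's theorem on singular spectrum.

\section{Poisson suspensions with the property PID}

The suspension $T_*$ moves by $T$ every point of a Poisson configuration of intensity $\mu$. We write $x(A)$ for the number of points of a configuration $x$ in a set $A$, and call it a \emph{count}.

\stat{Proposition 6.1.}{If an infinite rank-one construction $T$ has small overlaps, then $T_*$ has the property PID.}

Proof. Suppose that it does not, and take $\delta$ from (\ref{overlap}).

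\smallskip
\emph{Step 1. A joining of high order.} Passing to a minimal dependent set of coordinates, we get a nontrivial self-joining of some order $N\ge3$ in which any $N-1$ coordinates are independent. Then $\E f_1\cdots f_N\ne0$ for some bounded functions $f_i$ with zero mean, the $i$-th depending on the $i$-th coordinate.

As in King's paper \cite{Ki}, take the relatively independent square of this joining over the last coordinate, and then forget that coordinate. We obtain a self-joining of order $2N-2$ in which any $2N-3$ coordinates are independent. It is nontrivial, because the conditional expectation of $f_1\cdots f_{N-1}$ given the last coordinate is not zero. Repeating this, we may assume that $N=m+2$ with $m\delta>1$.

\smallskip
\emph{Step 2. A nonzero correlation.} The counts of the levels of the towers generate the whole $\sigma$-algebra, and their joint laws are determined by their moments. So for some $j_0$, some mixed factorial moment of the counts of the levels of $A=X_{j_0}$ differs from its value for the trivial joining.

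Colour the points of each configuration independently and uniformly with sufficiently many colours. The colour classes of one configuration are independent Poisson processes, of intensity $\theta\mu$ with $0<\theta\le1$. Up to a constant, the factorial moment is the expectation of a product of counts taken in distinct colour classes. This expectation differs from the product of the expectations. By telescoping, one of the counts has nonzero covariance with the product of some of the others.

Call the coloured configuration containing this count $z$. Call one of the other configurations $y$, and call the rest $x=(x_1,\dots,x_m)$. We have obtained
$$S=\E\bigl(z^0(A_0)-\theta\mu(A_0)\bigr)FG\ne0,\qquad F=\prod_{i=1}^qx^i(A_i).$$
Here $A_0,\dots,A_q\subset A$ are levels of $X_{j_0}$, $z^0$ is a colour class of $z$, and $x^1,\dots,x^q$ are distinct, hence independent, colour classes of $x$. The factor $G$ is a product of counts of levels of $X_{j_0}$ in $y$ and in the other colour classes of $z$. Replace $G$ by $\min(G,M)$, with $M$ so large that still $S\ne0$. Let $F(t),G(t)$ be obtained by replacing all sets with their images under $T^{-t}$. Below, $C$ denotes constants that do not depend on $j$, nor on the parameters $R,\kappa$ introduced later.

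Take a large $j$, and write $h,w,\Lambda$ for $h_j,w_j,\Lambda_j$. Put
$$\zeta(n)=z^0(T^{-n}E_j),\qquad |n|<h .$$
Let $Z'$ be the collection of the same counts for the other colours of $z$, and let $Z=(\zeta,Z')$. For $0\le t<h$, the value $G(t)$ is a function of $(y,Z')$. The collection $Z$ consists of at most $Ch$ Poisson variables with mean at most $w$. So its Shannon entropy is at most $Chw\Lambda$.

Put $B(\ell)=1$ if $0\le\ell<h$ and $T^\ell E_j\subset A_0$, and $B(\ell)=0$ otherwise. Then $\sum B(\ell)=\mu(A_0)/w$ and $z^0(T^{-t}A_0)=\sum_nB(t-n)\zeta(n)$. By stationarity,
\begin{equation}\label{score}
hS=\E\sum_{|n|<h}(\zeta(n)-\theta w)\,S_n,\qquad S_n=\sum_{0\le t<h}B(t-n)F(t)G(t).
\end{equation}

\emph{Step 3. Thinning removes the information.} Let $p=1/\lfloor\Lambda^\delta\rfloor$, and thin $x_1,\dots,x_m$ one after another. At every stage, all proper subfamilies of $(x_1,\dots,x_m,y,Z)$ are independent. So if $V$ denotes all members other than $x_i$ and $Z$, then
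$$I(Z;x_i,V)=I(Z;x_i\,|V)=I(x_i;Z,V).$$
By Lemma 2.1, each thinning multiplies this quantity by at most $p$. Let $\tilde x$ be the thinned family, and put $W=(\tilde x,y,Z')$. Since $\zeta$ is independent of $Z'$ and $m\delta>1$,
\begin{equation}\label{info}
I(\zeta;W)\le I(Z;\tilde x,y)\le Cp^mhw\Lambda=o(hw).
\end{equation}

\emph{Step 4. Thinning preserves the sums $S_n$.} Define $\tilde S_n$ by replacing $F(t)$ in $S_n$ with
$$\tilde F(t)=p^{-q}\prod_i\tilde x^i(A_{i,t}),\qquad A_{i,t}=T^{-t}A_i .$$
It is a function of $W$. Given $(x,y,z)$, the variable $\tilde F(t)$ has mean $F(t)$. The conditional covariance of $\tilde F(s)$ and $\tilde F(t)$ is
$$c(s,t)=\prod_i\Bigl(x^i(A_{i,s})\,x^i(A_{i,t})+(p^{-1}-1)\,x^i(A_{i,s}\cap A_{i,t})\Bigr)-\prod_ix^i(A_{i,s})\,x^i(A_{i,t}).$$
This is a nonnegative function of $x$ alone. Since the $x^i$ are independent,
$$\E\,c(s,t)\le C\bigl((1+\Lambda^\delta u_{s-t})^q-1\bigr).$$
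Put $V_n=\sum_{s,t}B(s-n)B(t-n)c(s,t)$. We have $w\sum_\ell B(\ell)B(\ell+k)\le u_k$, and this sum vanishes for $|k|\ge h$. Therefore
$$\E\bigl(|\tilde S_n-S_n|\ \big|\ x,y,z\bigr)\le M\sqrt{V_n},\qquad \E V_n\le C\eps_j/w^2 .$$
Also $|S_n|\le U_n:=M\sum_tB(t-n)F(t)$, and $\E U_n^2\le C/w^2$.

Fix $R>1$, and let $S_n^*$ be the point of $[-R/w,R/w]$ nearest to $\tilde S_n$. Then
$$|S_n^*-S_n|\le|\tilde S_n-S_n|+wU_n^2/R .$$
The variables $V_n$ and $U_n$ are functions of $x$, so they are independent of $\zeta(n)$. Since $\E|\zeta(n)-\theta w|\le2w$, we get
\begin{equation}\label{error}
\E\bigl|(\zeta(n)-\theta w)(S_n^*-S_n)\bigr|\le C\bigl(\sqrt{\eps_j}+1/R\bigr).
\end{equation}

\emph{Step 5. The correlation vanishes.} Let $n$ run over one of the two ranges $-h<n\le0$ and $0<n<h$. In each range the sets $T^{-n}E_j$ are disjoint. So the $\zeta(n)$ are independent Poisson variables with mean $\theta w$. Fix $\kappa\in(0,1)$, and put $\tau_n=\pm\kappa wS_n^*/R$, with a common sign. These are functions of $W$, and $|\tau_n|\le\kappa$. By (\ref{dv}) and (\ref{info}),
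$$\E\sum_n(\zeta(n)-\theta w)\tau_n\le I(\zeta;W)+\E\sum_n\theta w\,(e^{\tau_n}-1-\tau_n)\le o(hw)+hw\kappa^2 .$$
Together with (\ref{score}) and (\ref{error}), this gives
$$|S|\le C\bigl(\sqrt{\eps_j}+1/R\bigr)+2R\bigl(\kappa+o(1)/\kappa\bigr).$$
Let $j\to\infty$, then $\kappa\to0$, and then $R\to\infty$. We obtain $S=0$, a contradiction. \done

\medskip
Proposition 6.1 and Lemmas 5.1 and 5.2 give our second result.

\stat{Theorem 6.2.}{Let $T$ be a rank-one construction with infinite invariant measure. Suppose that $T$ is a Sidon construction with $r_j\to\infty$, or that $\mu(E_1\cap T^nE_1)=O((\log n)^{-\alpha})$ for some $\alpha>0$. Then every pairwise independent self-joining of $T_*$, of any order, is trivial.}

Remark. The general question of del Junco and Rudolph is not settled here, nor is its restriction to all Poisson suspensions of zero entropy. The proof of Proposition 6.1 has to remove $\log(1/w_j)$ units of information per particle, and this is why it needs a rate in (\ref{overlap}). Can the rate be dropped for rank-one constructions? The results above also suggest a strengthening of Ryzhikov's theorem on homoclinic groups: \emph{does an automorphism with zero entropy and an ergodic homoclinic group always have the property PID?}

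\end{document}
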